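\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lin}{\mathrm{lin}}

\begin{document}

\title[Optimal sampling recovery in $L^p$]
{Optimal sampling recovery in $L^p$\\ for functions of mixed smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal order of recovery in $L^p$, $1<p<\infty$, from $m$ point values, for the Sobolev space $W^r_p(\T^d)$ of mixed smoothness $r>\max(1/p,1/2)$. The order is $m^{-r}(\log m)^{(d-1)r}$, as was known for $p=2$. It is attained by an explicit linear operator which combines sparse grids with Frolov lattices.
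\end{abstract}

\maketitle

\section{Introduction}

Smolyak \cite{Sm} showed how to recover a function of mixed smoothness from its values on a sparse grid, and Dolbeault--Krieg--Ullrich \cite{DKU} found the optimal order of recovery in $L^2$. The corresponding question in $L^p$, $p\ne2$, is a long-standing open problem of hyperbolic cross approximation; see \cite[Chapter 5]{DTU}. In this paper we answer it for all $1<p<\infty$ and smoothness $r>\max(1/p,1/2)$, with explicit nodes. The proof adapts the almost orthogonality method which Han--Li--Lin--Tan \cite{HLLT} used for singular integrals associated with Zygmund dilations.

We begin with the problem and its history. Let $d\ge2$ and $\T=\R/\Z$. Functions on $\T^d$ are regarded as periodic functions on $\R^d$. For $s\in\N_0^d$ put $|s|=s_1+\dots+s_d$, and let $f_s$ be the part of the Fourier series of $f$ with frequencies $k$ in the block $\lfloor 2^{s_j-1}\rfloor\le|k_j|<2^{s_j}$, $1\le j\le d$. For $1<p<\infty$ and $r>0$, the space $W^r_p$ is defined by the norm
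\[
\|f\|_{W^r_p}=\Big\|\Big(\sum_s 4^{r|s|}|f_s|^2\Big)^{1/2}\Big\|_p .
\]
By the Littlewood--Paley theorem, for integer $r$ this is equivalent to the sum of the norms $\|\partial^\alpha f\|_p$ with $\max_j\alpha_j\le r$. If $r>1/p$, then $W^r_p$ embeds in $C(\T^d)$.

For a normed space $X$ of continuous functions, the sampling numbers are
\[
\varrho_m(X)_q=\inf_{x^1,\dots,x^m,\ \Psi}\ \sup_{\|f\|_X\le1}
\big\|f-\Psi\big(f(x^1),\dots,f(x^m)\big)\big\|_q ,
\]
where $\Psi:\mathbb C^m\to L^q(\T^d)$ is arbitrary. We write $\varrho_m^{\lin}(X)_q$ when $\Psi$ is required to be linear.

For $1<q\le p<\infty$ and $r>\max(1/p,1/2)$ it is known that
\begin{equation}\label{eq:old}
m^{-r}(\log m)^{(d-1)r}\lesssim\varrho_m^{\lin}(W^r_p)_q
\lesssim m^{-r}(\log m)^{(d-1)(r+1/2)} .
\end{equation}
The left side is the order of the linear widths, where arbitrary linear functionals may be used. The right side comes from Smolyak's algorithm. Following work of Temlyakov \cite{Te}, it was proved by Sickel--Ullrich \cite{SU} for $p\le2$, and by Dinh D\~ung \cite{Du} and Byrenheid--Ullrich \cite{BU} in general.

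For $p=q=2$ the upper bound was long expected to be sharp. Krieg--Ullrich \cite{KU} disproved this by using random nodes. Nagel--Sch\"afer--Ullrich \cite{NSU} improved their estimate by means of the solution of the Kadison--Singer problem \cite{MSS}. Finally, it was shown in \cite{DKU} that the left side of \eqref{eq:old} is the true order for $p=q=2$, and hence for $q\le2\le p$. These are Hilbert space arguments, in which the nodes are obtained by random choice and subsampling; see also \cite{BSU}. Related methods for other norms and for nonlinear recovery are developed in \cite{KPUU,JUV}. To our knowledge, however, \eqref{eq:old} has remained the best estimate when $q\le p<2$ or $2<q\le p$, and in particular whenever $p=q\ne2$.

Our main estimate is the following.

\begin{thm}\label{thm:main}
Let $d\ge2$ and $L\ge2$ be integers. For every integer $n\ge1$, the linear operator $A_n$ defined in \eqref{eq:An} uses at most $C_{d,L}2^nn^{d-1}$ values of $f$. If $1<p<\infty$ and $\max(1/p,1/2)<r<L$, then
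\[
\|f-A_nf\|_p\le C\,2^{-rn}\|f\|_{W^r_p},
\]
where $C$ is independent of $n$ and $f$.
\end{thm}

The operator $A_n$ does not depend on $p$ or $r$. Its construction involves no random choice and no selection procedure, so that even for $p=2$ it gives information not contained in \cite{DKU}. Theorem \ref{thm:main} closes the gap in \eqref{eq:old}.

\begin{thm}\label{thm:order}
Let $1<p<\infty$, $1\le q\le p$ and $r>\max(1/p,1/2)$. Then, for $m\ge2$,
\[
\varrho_m(W^r_p)_q\asymp\varrho_m^{\lin}(W^r_p)_q\asymp m^{-r}(\log m)^{(d-1)r}.
\]
\end{thm}

The same operators are optimal for a range of Besov spaces $B^r_{p,\theta}$. The norm of $B^r_{p,\theta}$ is the $\ell^\theta$ norm of the sequence $(2^{r|s|}\|f_s\|_p)_s$, and $\theta=\infty$ gives the Nikol'skii space $H^r_p$.

\begin{cor}\label{cor:besov}
Let $2\le p<\infty$, $2\le\theta\le\infty$, $1\le q\le p$ and $r>1/2$. Then, for $m\ge2$,
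\[
\varrho_m(B^r_{p,\theta})_q\asymp\varrho_m^{\lin}(B^r_{p,\theta})_q
\asymp m^{-r}(\log m)^{(d-1)(r+1/2-1/\theta)}.
\]
\end{cor}

Let us describe the idea. Smolyak's algorithm writes $f=\sum_lD_lf$, where $D_l$ is a mixed difference of sampling operators, and keeps the terms with $|l|\le n$. Each omitted term has a low frequency component. These components can reinforce one another over the roughly $n^{d-1}$ indices with $|l|=n+1$, and this causes the extra factor in \eqref{eq:old}. But computing the low frequency part of a sum of such terms is a problem of local \emph{integration}, for which Frolov's cubature formula \cite{Fr} is more efficient than a sparse grid. We therefore group the interactions between low and high levels into dyadic rectangles, as in the proof of the Rademacher--Menshov theorem, and use one cubature formula for each group. A group which replaces about $J$ of the grids with $|l|=n$ receives somewhat fewer than $J2^n$ nodes, and its error is about $J^{1/2-r}2^{-rn}$. For $r>1/2$, both the costs and the errors can be summed.

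To sum the errors in $L^p$ we follow the scheme of \cite{HLLT}: a square function estimate, an almost orthogonality bound in terms of the strong maximal function, and the Fefferman--Stein inequality. The kernels in \cite{HLLT} are product kernels with the additional factor
\[
\Big(\Big|\frac{x_1x_2}{x_3}\Big|+\Big|\frac{x_3}{x_1x_2}\Big|\Big)^{-\theta_2},
\]
which decays on both sides of a hyperplane in the space of logarithmic scales and thereby removes one parameter. Our error operators carry a factor of the same kind for the hyperplane $|s|=\text{const}$; see Proposition \ref{pro:ao}. As a result, orthogonality is needed in only $d-1$ of the variables. Maximal functions were used earlier for sampling operators in \cite{BU,Du} and for Frolov's formula in \cite{UU}.

\begin{rem}
For $p\le2$, Theorem \ref{thm:order} covers every $r$ for which point values are defined on $W^r_p$. We do not treat the range $1/p<r\le1/2$ when $p>2$, the endpoints $p=1,\infty$, or the case $q>p$. For the last of these see \cite{BU,DTU}.
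\end{rem}

Section 2 contains the construction of $A_n$ and the count of its nodes. The error estimate of Theorem \ref{thm:main} is proved in Section 3. In Section 4 we deduce Theorem \ref{thm:order} and Corollary \ref{cor:besov} and give an application to interpolation. Implicit constants may depend on $d$, $L$, the exponents, and the lattice and scaling function fixed below.

\section{Construction of the sampling operators}

We first prove a cubature estimate which will be applied at every scale. Let $\xi_1,\dots,\xi_d$ be the roots of a monic irreducible polynomial $\chi\in\Z[x]$ of degree $d$ whose roots are all real. Frolov's choice is $\chi(x)=\prod_{j=1}^d(x-2j+1)-1$. The vectors $(v(\xi_j))_{j=1}^d$, $v\in\Z[x]$, form a lattice, whose dual consists of the vectors $(v(\xi_j)/\chi'(\xi_j))_{j=1}^d$. Let $\Lambda$ be the dilate of this lattice with covolume one. The product $\prod_jv(\xi_j)$ is a nonzero integer unless all its factors vanish. Hence there is $c_0>0$ such that
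\[
|y_1\cdots y_d|\ge c_0\qquad\text{for all nonzero } y\in\Lambda\cup\Lambda^* .
\]

All boxes below have sides parallel to the axes. A box of volume less than $c_0$ contains at most one point of each of these two lattices. By subdividing boxes and rescaling we obtain, for $N\ge1$:
\begin{itemize}
\item[(F1)] a box of volume $V$ contains $\lesssim1+NV$ points of $N^{-1/d}\Lambda$;
\item[(F2)] for each fixed $\beta\ge1$, a box of volume $V$ centered at the origin contains $\lesssim(V/N)^\beta$ nonzero points of $N^{1/d}\Lambda^*$.
\end{itemize}
In (F2) we used that there are no such points when $V<c_0N$. For a continuous function $G$ of compact support, put
\[
\F_N(G)=\frac1N\sum_{y\in N^{-1/d}\Lambda}G(y)\quad\text{if } N\ge1,
\qquad \F_N(G)=0\quad\text{if } 0<N<1 .
\]

\begin{lem}\label{lem:cub}
Let $1\le u<\infty$, $1/u\le\rho<L$, $K\ge1$ and $\lambda\in\N_0^d$. Suppose that $G$ is supported in $[-K,K]^d$ and has continuous derivatives satisfying
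\[
\|\partial^\alpha G\|_{L^u(\R^d)}\le H2^{\alpha\cdot\lambda},\qquad\alpha\in\{0,\dots,L\}^d .
\]
Then, for all $N>0$,
\[
\Big|\F_N(G)-\int G\Big|\le CH\big(2^{|\lambda|}/N\big)^\rho,
\]
where $C$ is independent of $G$, $H$, $\lambda$ and $N$.
\end{lem}

\begin{proof}
Since $|\int G|\lesssim H$, we may assume that $N\ge1$. We consider two cases.

Case 1. $2^{|\lambda|}\le N$. Given $\gamma\in\R^d$, let $e_j\ge0$ be the least integer with $|\gamma_j|\le2^{\lambda_j+e_j}$. Integrating by parts $L$ times in each variable with $e_j>0$ gives $|\widehat G(\gamma)|\lesssim H2^{-L|e|}$. Put $\beta=\max(1,\rho)<L$. By (F2),
\[
\sum_{0\ne\gamma\in N^{1/d}\Lambda^*}|\widehat G(\gamma)|
\lesssim H\sum_{e\in\N_0^d}2^{-L|e|}\big(2^{|\lambda|+|e|}/N\big)^\beta
\lesssim H\big(2^{|\lambda|}/N\big)^\rho .
\]
The Poisson summation formula gives the assertion.

Case 2. $2^{|\lambda|}>N$. Partition $\R^d$ into boxes $R$ with sides $2^{-\lambda_1},\dots,2^{-\lambda_d}$. By (F1), each $R$ contains $O(1)$ nodes, and the support of $G$ contains $O(N)$ nodes. The fundamental theorem of calculus, applied in each variable, gives
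\[
\sup_R|G|^u\lesssim2^{|\lambda|}\sum_{\alpha\in\{0,1\}^d}2^{-u\alpha\cdot\lambda}\int_R|\partial^\alpha G|^u .
\]
By H\"older's inequality,
\[
|\F_N(G)|\lesssim\Big(\frac1N\sum_R\sup_R|G|^u\Big)^{1/u}
\lesssim H\big(2^{|\lambda|}/N\big)^{1/u}.
\]
Since $\rho\ge1/u$ and $|\int G|\lesssim H$, the lemma follows.
\end{proof}

Next we introduce two families of operators in one variable. Fix a real, compactly supported, orthonormal Daubechies scaling function $\varphi\in C^L(\R)$, and take $K\ge1$ such that its support lies in $[-K,K]$. For integers $a\ge1$ put
\[
P_ag(x)=\sum_{\nu\in\Z}\Big(\int_\R\varphi(y)\,g\big(2^{-a}(\nu+y)\big)\,dy\Big)\varphi(2^ax-\nu).
\]
Set $P_0=0$ and $\Delta_t=P_t-P_{t-1}$ for $t\ge1$. We use the following standard facts \cite{Da,Me}.
\begin{itemize}
\item[(W1)] On $\R$, each $P_a$ with $a\ge1$ reproduces polynomials of degree less than $L$.
\item[(W2)] On $L^2(\T)$, the $P_a$ are orthogonal projections with increasing ranges.
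\item[(W3)] The operators $\sum_t\theta_t\Delta_t$ with $|\theta_t|\le1$ are uniformly bounded on $L^p(\T)$ for $1<p<\infty$.
\end{itemize}
Let $w_0,\dots,w_{L-1}$ be the numbers for which $\sum_kw_kv(k)=\int\varphi v$ for all polynomials $v$ of degree less than $L$. Set $I_0=0$ and, for $a\ge1$,
\[
I_ag(x)=\sum_{\nu\in\Z}\Big(\sum_{k=0}^{L-1}w_k\,g\big(2^{-a}(\nu+k)\big)\Big)\varphi(2^ax-\nu).
\]
For $a\ge1$, the operator $I_a$ reproduces polynomials of degree less than $L$, and $P_aI_a=I_a$. The value $I_ag(x)$ depends on $O(1)$ values of $g$, taken at points of $2^{-a}\Z$ within distance $O(2^{-a})$ of $x$.

Put $D_l=I_l-I_{l-1}$. For an interval of integers $(a,b]$ write
\[
\Delta_{(a,b]}=P_b-P_a,\qquad D_{(a,b]}=I_b-I_a .
\]
A multi-index or a product of intervals as a subscript denotes the tensor product of the corresponding operators.

If $f$ is a trigonometric polynomial on $\T^d$, Taylor's formula gives $\|D_lf\|_\infty\le C_f2^{-L|l|}$ and $f=\sum_lD_lf$. Since $P_lD_l=D_l$ and the $\Delta_t$ are uniformly bounded on $L^\infty$, we have
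\begin{equation}\label{eq:tri}
f=\sum_{(t,l)\in\Omega}\Delta_tD_lf,\qquad
\Omega=\{(t,l):1\le t_j\le l_j,\ 1\le j\le d\},
\end{equation}
with absolute convergence in the uniform norm.

We now partition $\Omega$. A dyadic block of length $2^k$ is an interval $(\nu2^k,(\nu+1)2^k]$ with $\nu\in\N_0$. Define families of pairs $(T,W)$ of intervals of positive integers as follows.
\begin{itemize}
\item $\mathcal U_0$ consists of the pairs $T=W=\{l\}$, $l\ge1$. For $k\ge1$, $\mathcal U_k$ consists of the pairs in which $T$ and $W$ are the left and right halves of a dyadic block of length $2^k$.
\item $\mathcal V_0$ consists of the pairs $T=(0,l]$, $W=\{l\}$, $l\ge1$. For $k\ge1$, $\mathcal V_k$ consists of the pairs in which $W=(a,b]$ is a dyadic block of length $2^{k-1}$ with $a>0$, and $T=(0,a]$.
\end{itemize}
For $1\le t\le l$, let $k(t,l)$ be the least $k\ge0$ such that $t$ and $l$ lie in one dyadic block of length $2^k$. The rectangles $T\times W$ from $\mathcal U_k$ partition the set where $k(t,l)=k$. Those from $\mathcal V_k$ partition the set where $k(t,l)\ge k$.

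A \emph{shape} $\sigma$ consists of an index $i\in\{1,\dots,d\}$ and integers $k_j\ge0$, $j\ne i$. Given $\sigma$, put
\[
k_i=\max\big(\{k_j+1:j<i\}\cup\{k_j:j>i\}\big),\qquad
h=h(\sigma)=\sum_{j\ne i}k_j .
\]
A \emph{tile} of shape $\sigma$ is a set $B=T\times W$, with $T=\prod_jT_j$ and $W=\prod_jW_j$, such that
\[
(T_i,W_i)\in\mathcal V_{k_i},\qquad (T_j,W_j)\in\mathcal U_{k_j}\quad(j\ne i).
\]
Let $\B_\sigma$ be the set of these tiles. A point $(t,l)\in\Omega$ lies in a tile of shape $\sigma$ exactly when $k(t_j,l_j)=k_j$ for $j\ne i$ and $i$ is the first index at which $k(t_j,l_j)$ is largest. Thus the tiles of all shapes partition $\Omega$.

For a tile we always write $W_j=(a_j,b_j]$ and $\bar a=a+(1,\dots,1)$. Since $|W_j|=\lceil2^{k_j-1}\rceil$, we have
\begin{equation}\label{eq:sides}
|W_j|\le|W_i|,\qquad h\le d|W_i|,\qquad\prod_{j\ne i}|W_j|\le2^h .
\end{equation}
Moreover $T_j\subset(0,\bar a_j]$, so that $\Delta_T=\Delta_TP_{\bar a}$. Hence \eqref{eq:tri} becomes
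\begin{equation}\label{eq:tiles}
f=\sum_\sigma\sum_{B\in\B_\sigma}\Delta_TP_{\bar a}D_Wf .
\end{equation}

The operator $A_n$ is obtained by replacing the integrals in $P_{\bar a}$ by cubature sums. Put
\[
n_\sigma=n+h-\sqrt h,\qquad N_B=2^{n_\sigma-|a|}\quad(B\in\B_\sigma),
\]
and let $\Phi(y)=\varphi(y_1)\cdots\varphi(y_d)$. If $|b|\le n$, set $\widetilde P_B=P_{\bar a}$. If $|b|>n$, set
\[
\widetilde P_Bg(x)=\sum_{\nu\in\Z^d}
\F_{N_B}\Big(\Phi(\cdot)\,g\big(2^{-\bar a}(\nu+\cdot)\big)\Big)\,\Phi(2^{\bar a}x-\nu),
\]
where $2^{\pm\bar a}$ acts coordinatewise. Note that $\widetilde P_B=0$ when $|a|>n_\sigma$. We define
\begin{equation}\label{eq:An}
A_nf=\sum_\sigma\sum_{B\in\B_\sigma}\Delta_T\widetilde P_BD_Wf .
\end{equation}

\begin{lem}\label{lem:count}
The sum \eqref{eq:An} has finitely many nonzero terms, and it uses the values of $f$ on a fixed set of $O(2^nn^{d-1})$ points of $\T^d$.
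\end{lem}

\begin{proof}
There are finitely many tiles with $|b|\le n$. For these, $D_Wf$ is determined by the values of $f$ on the grid $2^{-b}\Z^d$. Modulo $\Z^d$, the union of these grids has at most $\sum_{|b|\le n}2^{|b|}\lesssim2^nn^{d-1}$ points.

The remaining nonzero terms come from tiles with $|b|>n$ and $|a|\le n_\sigma$, which we call active. For an active tile, the coefficients in $\widetilde P_Bg$ have period $2^{\bar a_j}$ in $\nu_j$, and each uses $O(N_B)$ values of $g$. Each value of $g=D_Wf$ uses $O(1)$ values of $f$. An active tile therefore requires $O(2^{n_\sigma})$ values of $f$.

Fix $\sigma$. For $j\ne i$, at most $2n_\sigma2^{-k_j}$ pairs in $\mathcal U_{k_j}$ have $a_j\le n_\sigma$. Indeed, if $k_j=0$ there are at most $n_\sigma+1$, and otherwise $a_j$ is a positive multiple of $2^{k_j-1}$. By \eqref{eq:sides}, an active tile also satisfies
\[
n<|b|\le|a|+d|W_i|\le n+2d|W_i| .
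\]
Once the other pairs are chosen, this leaves at most $2d$ choices of $(T_i,W_i)$. Hence there are $O(n_\sigma^{d-1}2^{-h})$ active tiles of shape $\sigma$.

There are $O((1+h)^{d-2})$ shapes with a given $h$. Thus the number of active tiles is finite, and the number of values they require is at most a constant times
\[
\sum_\sigma n_\sigma^{d-1}2^{-h}2^{n_\sigma}
\lesssim2^nn^{d-1}\sum_{h\ge0}(1+h)^{2d-3}2^{-\sqrt h}\lesssim2^nn^{d-1}.\qedhere
\]
\end{proof}

\section{$L^p$ error estimates}

We now prove the inequality in Theorem \ref{thm:main}. The argument has three ingredients:
\begin{itemize}
\item a Littlewood--Paley inequality in $d-1$ variables;
\item the vector-valued inequality for the strong maximal function;
\item an almost orthogonality estimate for the error on one tile.
\end{itemize}

For a shape $\sigma$ and a tile $B\in\B_\sigma$, write $B=(B_i,B')$, where $B_i=(T_i,W_i)$ and $B'$ consists of the other $d-1$ pairs. Let $\Delta_{B'}$ be the product of the operators $\Delta_{T_j}$, $j\ne i$, each acting in its own variable. The intervals $T$ occurring in one family $\mathcal U_k$ are disjoint. Hence (W3) and Khinchin's inequality, used in each of these variables, give
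\[
\Big\|\Big(\sum_{B'}|\Delta_{B'}g|^2\Big)^{1/2}\Big\|_{p'}\lesssim\|g\|_{p'} .
\]
By duality,
\begin{equation}\label{eq:LP}
\Big\|\sum_{B'}\Delta_{B'}g_{B'}\Big\|_p\lesssim\Big\|\Big(\sum_{B'}|g_{B'}|^2\Big)^{1/2}\Big\|_p ,
\qquad1<p<\infty,
\end{equation}
uniformly in $\sigma$.

Let $\M$ be the strong maximal operator and put $\M_ug=(\M|g|^u)^{1/u}$. The Fefferman--Stein inequality \cite{FS} on $L^{p/u}(\ell^{2/u})$, applied in each variable, gives
\begin{equation}\label{eq:FS}
\Big\|\Big(\sum_s(\M_ug_s)^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum_s|g_s|^2\Big)^{1/2}\Big\|_p ,
\qquad1\le u<\min(p,2),
\end{equation}
for every sequence of functions $g_s$ on $\T^d$.

The error on a tile $B$ is described by the operator
\[
E_B=(P_{\bar a}-\widetilde P_B)D_W .
\]

\begin{pro}\label{pro:ao}
Let $1\le u<\infty$, $1/u<r<L$ and $\varepsilon=\frac12\min(r-1/u,L-r)$. Let $s\in\N_0^d$, and let $g$ be a trigonometric polynomial of degree at most $2^{s_j}$ in $x_j$ for each $j$. Then, for all $\sigma$, $B\in\B_\sigma$ and $x$,
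\[
|E_Bg(x)|\lesssim2^{r(|s|-n_\sigma)}\,2^{-\varepsilon\left||s|-n_\sigma\right|}
\prod_{j=1}^d2^{-\varepsilon\dist(s_j,[a_j,b_j])}\ \M_ug(x).
\]
\end{pro}

We first show how the theorem follows from this estimate.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The number of nodes was estimated in Lemma \ref{lem:count}. Trigonometric polynomials are dense in $W^r_p$, and point evaluations are continuous on this space. We may therefore assume that $f$ is a trigonometric polynomial. By \eqref{eq:tiles} and \eqref{eq:An},
\[
f-A_nf=\sum_\sigma e_\sigma,\qquad e_\sigma=\sum_{B\in\B_\sigma}\Delta_TE_Bf .
\]
Since $r>\max(1/p,1/2)$, we can choose $1<u<\min(p,2)$ with $1/u<r$.

Fix $\sigma$ and write
\[
e_\sigma=\sum_{B'}\Delta_{B'}g_{B'},\qquad g_{B'}=\sum_{B_i}\Delta_{T_i}E_Bf .
\]
The interval $T_i$ has the form $(0,t]$, so $\Delta_{T_i}$ is the operator $P_t$ acting in $x_i$. On continuous functions it is dominated pointwise by a constant times $\M$. The intervals $W$ in any one family $\mathcal U_k$ or $\mathcal V_k$ are disjoint, and consequently
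\begin{equation}\label{eq:windows}
\sum_{W_j}2^{-\varepsilon\dist(s_j,[a_j,b_j])}\lesssim1,\qquad1\le j\le d .
\end{equation}
Put $F_s=2^{r|s|}f_s$. We apply Proposition \ref{pro:ao} to each $f_s$ and use \eqref{eq:windows} with $j=i$. This gives
\[
|g_{B'}|\lesssim2^{-rn_\sigma}\sum_s\kappa(s,B')\,\M\M_uF_s,
\]
where
\[
\kappa(s,B')=2^{-\varepsilon\left||s|-n_\sigma\right|}\prod_{j\ne i}2^{-\varepsilon\dist(s_j,[a_j,b_j])}.
\]
By \eqref{eq:windows}, $\sum_{B'}\kappa(s,B')\lesssim1$. To sum over $s$, we first sum the factor $2^{-\varepsilon||s|-n_\sigma|}$ over $s_i$ and then use \eqref{eq:sides}:
\[
\sum_s\kappa(s,B')\lesssim\prod_{j\ne i}|W_j|\le2^h .
\]
The Cauchy--Schwarz inequality now yields
\[
\sum_{B'}|g_{B'}|^2\lesssim2^{-2rn_\sigma}2^h\sum_s(\M\M_uF_s)^2 .
\]
By \eqref{eq:LP} and two applications of \eqref{eq:FS},
\[
\|e_\sigma\|_p\lesssim2^{-rn_\sigma}2^{h/2}\|f\|_{W^r_p}.
\]
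Summing over the shapes, we obtain
\[
\|f-A_nf\|_p\lesssim2^{-rn}\|f\|_{W^r_p}\sum_{h\ge0}(1+h)^{d-2}\,2^{-(r-1/2)h+r\sqrt h}.
\]
The series converges because $r>1/2$.
\end{proof}

It remains to prove Proposition \ref{pro:ao}. It rests on a lemma in one variable, for which we use the local means
\[
\mu_eg(z)=\Big(\int_\R\frac{2^e|g(y)|^u}{(1+2^e|y-z|)^2}\,dy\Big)^{1/u},\qquad e\in\N_0 .
\]

\begin{lem}\label{lem:1d}
Let $1\le u<\infty$, $1/u<\rho<L$ and $0<\varepsilon\le\min(\rho-1/u,L-\rho)$. Let $0\le a<b$ and $s\ge0$ be integers. Then $I_b-I_a$ is a sum of at most two linear operators $R$ with the following property. There are $H>0$ and $\lambda\in\N_0$, depending on $R$, such that
\begin{equation}\label{eq:H}
H2^{\rho\lambda}\le2^{\rho(s-a)}2^{-\varepsilon\dist(s,[a,b])}
\end{equation}
and
\begin{equation}\label{eq:R}
\Big(2^a\int_{|z-x|\le K2^{-a}}|(Rg)^{(\alpha)}(z)|^u\,dz\Big)^{1/u}
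\lesssim H2^{(a+\lambda)\alpha}\,\mu_{\min(a,s)}g(x)
\end{equation}
for all $x\in\R$, $0\le\alpha\le L$ and trigonometric polynomials $g$ of degree at most $2^s$.
\end{lem}

\begin{proof}
Clearly $\mu_eg(z)\asymp\mu_eg(z')$ when $|z-z'|\lesssim2^{-e}$. We also have
\begin{equation}\label{eq:avg}
\Big(2^a\int_{|z-x|\le K2^{-a}}\mu_eg(z)^u\,dz\Big)^{1/u}\lesssim\mu_{\min(a,e)}g(x).
\end{equation}
For $e\le a$ this follows from the preceding observation. For $e>a$ it follows from Fubini's theorem and the bound
\[
\int_{|z-x|\le K2^{-a}}\frac{2^e\,dz}{(1+2^e|y-z|)^2}\lesssim\frac1{(1+2^a|y-x|)^2}.
\]
Let $\eta$ be a Schwartz function with $\widehat\eta=1$ on $[-1,1]$. Differentiating the identity $g=g*2^s\eta(2^s\cdot)$ and using H\"older's inequality, we get
\begin{equation}\label{eq:bern}
|g^{(\alpha)}(z)|\lesssim2^{s\alpha}\mu_sg(z),\qquad0\le\alpha\le L .
\end{equation}

Let $e\ge\max(s,1)$, and let $v$ be the Taylor polynomial of $g$ at $z$ of degree $L-1$. Then $I_eg-g=I_e(g-v)-(g-v)$. By \eqref{eq:bern}, $|g-v|\lesssim2^{L(s-e)}\mu_sg(z)$ within distance $O(2^{-e})$ of $z$. Moreover, $(g-v)^{(\alpha)}(z)$ vanishes for $\alpha<L$ and equals $g^{(L)}(z)$ for $\alpha=L$. Therefore
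\begin{equation}\label{eq:fine}
|(I_eg-g)^{(\alpha)}(z)|\lesssim2^{e\alpha}2^{L(s-e)}\mu_sg(z),\qquad0\le\alpha\le L .
\end{equation}

We claim that, for every $e\ge1$, with $e'=\min(e,s)$,
\begin{equation}\label{eq:any}
|(I_eg)^{(\alpha)}(z)|\lesssim2^{e'\alpha}2^{(s-e')/u}\mu_{e'}g(z),\qquad0\le\alpha\le L .
\end{equation}
If $e\ge s$, this follows from \eqref{eq:bern} and \eqref{eq:fine}. If $e<s$, the left side is at most a constant times $2^{e\alpha}\sup|g(z')|$, where the supremum is over $|z'-z|\lesssim2^{-e}$. For such $z'$,
\[
|g(z')|\lesssim\mu_sg(z')\le2^{(s-e)/u}\mu_eg(z')\lesssim2^{(s-e)/u}\mu_eg(z),
\]
which proves the claim. We now distinguish two cases.

Case 1. $s<a$. Take $R=I_b-I_a$, $H=2^{L(s-a)}$ and $\lambda=0$. Since $\alpha\le L$, the right side of \eqref{eq:fine} for $e=b$ is at most its value for $e=a$. Thus \eqref{eq:R} follows from \eqref{eq:fine} and \eqref{eq:avg}. Also $H=2^{\rho(s-a)}2^{-(L-\rho)(a-s)}$, which gives \eqref{eq:H}.

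Case 2. $s\ge a$. Take the two operators $I_b$ and $-I_a$, omitting the second if $a=0$. For $R=\pm I_e$ put $e'=\min(e,s)$, $H=2^{(s-e')/u}$ and $\lambda=e'-a\ge0$. Then \eqref{eq:R} follows from \eqref{eq:any} and \eqref{eq:avg}. Finally,
\[
H2^{\rho\lambda}=2^{\rho(s-a)}2^{-(\rho-1/u)(s-e')},
\]
and $s-e'\ge\max(s-b,0)=\dist(s,[a,b])$. This gives \eqref{eq:H}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:ao}]
If $|b|\le n$, then $E_B=0$, so we assume that $|b|>n$. Let $\rho=r-\varepsilon$ if $|s|\ge n_\sigma$, and $\rho=r+\varepsilon$ otherwise. Then $\varepsilon\le\min(\rho-1/u,L-\rho)$ and
\begin{equation}\label{eq:rho}
2^{\rho(|s|-n_\sigma)}=2^{r(|s|-n_\sigma)}2^{-\varepsilon\left||s|-n_\sigma\right|}.
\end{equation}

By Lemma \ref{lem:1d}, $D_W$ is a sum of at most $2^d$ operators $R=R_1\otimes\dots\otimes R_d$, where $R_j$ has parameters $H_j$ and $\lambda_j$. Fix one of them, and put $H=\prod_jH_j$ and $\lambda=(\lambda_1,\dots,\lambda_d)$. Fix $x$, and let $J$ be the box $\{z:|z_j-x_j|\le K2^{-a_j},\ 1\le j\le d\}$. Operators acting in the other variables do not increase the degree in $x_j$. We may therefore apply \eqref{eq:R} in each variable in turn. The resulting average of $|g|^u$ against a product of weights is dominated by $\M|g|^u(x)$, and so
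\[
\Big(2^{|a|}\int_J|\partial^\alpha Rg|^u\Big)^{1/u}\lesssim H2^{\alpha\cdot(a+\lambda)}\M_ug(x),
\qquad\alpha\in\{0,\dots,L\}^d .
\]

There are $O(1)$ indices $\nu\in\Z^d$ with $\Phi(2^{\bar a}x-\nu)\ne0$. For each of them, put
\[
G_\nu(y)=\Phi(y)\,(Rg)\big(2^{-\bar a}(\nu+y)\big).
\]
If $y$ is in the support of $\Phi$, then $2^{-\bar a}(\nu+y)\in J$. By Leibniz's rule,
\[
\|\partial^\alpha G_\nu\|_{L^u(\R^d)}\lesssim H2^{\alpha\cdot\lambda}\M_ug(x).
\]
Lemma \ref{lem:cub}, the identity $N_B=2^{n_\sigma-|a|}$ and \eqref{eq:H} now give
\begin{align*}
|(P_{\bar a}-\widetilde P_B)Rg(x)|
&\lesssim\sum_\nu\Big|\int G_\nu-\F_{N_B}(G_\nu)\Big|\\
&\lesssim H2^{\rho|\lambda|}2^{-\rho(n_\sigma-|a|)}\M_ug(x)\\
&\le2^{\rho(|s|-n_\sigma)}\prod_{j=1}^d2^{-\varepsilon\dist(s_j,[a_j,b_j])}\ \M_ug(x).
\end{align*}
We sum over the operators $R$ and use \eqref{eq:rho}. This proves the proposition, and with it Theorem \ref{thm:main}.
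\end{proof}

\section{Applications}

We now determine the sampling numbers. The lower bounds are of a standard kind (compare \cite[Chapter 4]{DTU}). We include a short proof which covers nonlinear recovery as well.

\begin{proof}[Proof of Theorem \ref{thm:order}]
Fix an integer $L>\max(r,1)$. For large $m$, let $n$ be the largest integer with $C_{d,L}2^nn^{d-1}\le m$. Then $2^{-n}\asymp m^{-1}(\log m)^{d-1}$. Since $\|\cdot\|_q\le\|\cdot\|_p$, Theorem \ref{thm:main} gives the upper bound for $\varrho_m^{\lin}$. For the remaining values of $m$ we use the zero operator.

For the lower bound, let $Y_n$ be the space of real trigonometric polynomials whose frequencies lie in the blocks with $|s|=n$. Each such block has $2^n$ elements, so $d_n=\dim Y_n\asymp2^nn^{d-1}$. Now let $n\ge1$ be the least integer with $d_n\ge2m$. Given $m$ nodes, let $Z$ be the subspace of $Y_n$ consisting of the polynomials which vanish at all of them. Let $g$ be a standard Gaussian vector in $Z$ for the $L^2$ inner product.

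The variance $V(x)$ of $g(x)$ is the squared norm of evaluation at $x$ on $Z$. Hence $V\le d_n$, while $\int V=\dim Z\ge d_n/2$. It follows that
\begin{equation}\label{eq:gauss}
\E\|g\|_1\asymp\int V^{1/2}\ge d_n^{-1/2}\int V\ge\tfrac12d_n^{1/2},
\qquad\E\|g\|_p\lesssim d_n^{1/2}.
\end{equation}
By the Littlewood--Paley theorem, $\|g\|_{W^r_p}\asymp2^{rn}\|g\|_p$. Thus there is $f\in Z$ with $\|f\|_{W^r_p}=1$ and $\|f\|_1\gtrsim2^{-rn}$. The functions $f$ and $-f$ give the same data, so every recovery map has error at least $\|f\|_q\ge\|f\|_1$ on one of them. Since again $2^{-n}\asymp m^{-1}(\log m)^{d-1}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:besov}]
Put $\gamma=(d-1)(1/2-1/\theta)$. Choose $\delta>0$ with $r-\delta>1/2$ and an integer $L>\max(r+\delta,1)$. Let $\|f\|_{B^r_{p,\theta}}\le1$ and $f^{[\ell]}=\sum_{|s|=\ell}f_s$. Since $r>1/p$, Nikol'skii's inequality shows that $\sum_\ell f^{[\ell]}$ converges uniformly to $f$. As $p,\theta\ge2$, the inequalities of Minkowski and H\"older give
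\[
\|f^{[\ell]}\|_{W^\rho_p}\le2^{\rho\ell}\Big(\sum_{|s|=\ell}\|f_s\|_p^2\Big)^{1/2}
\lesssim2^{(\rho-r)\ell}(1+\ell)^\gamma .
\]
We apply Theorem \ref{thm:main} to $f^{[\ell]}$, with smoothness $\rho=r+\delta$ if $\ell\le n$ and $\rho=r-\delta$ if $\ell>n$. The operator $A_n$ is the same in both cases, and hence
\[
\|f-A_nf\|_p\lesssim2^{-rn}\sum_{\ell\ge0}2^{-\delta|\ell-n|}(1+\ell)^\gamma\lesssim2^{-rn}n^\gamma .
\]
This gives the upper bound.

For the lower bound, take $n$, $Z$ and $g$ as in the second part of the preceding proof. For $|s|=n$, the variance of $g_s(x)$ is at most $2^n$, so $\E\|g_s\|_p\lesssim2^{n/2}$. The map $g\mapsto\|g_s\|_p$ is Lipschitz on $Z$ with constant at most $2^{n(1/2-1/p)}$. By Gaussian concentration and a union bound over the $O(n^{d-1})$ blocks,
\[
\E\max_{|s|=n}\|g_s\|_p\lesssim2^{n/2}+2^{n(1/2-1/p)}\sqrt{\log(n+1)}\lesssim2^{n/2}.
\]
Thus $\E\|g\|_{B^r_{p,\theta}}\lesssim2^{rn}2^{n/2}n^{(d-1)/\theta}$. Comparing this with \eqref{eq:gauss}, we find $f\in Z$ with $\|f\|_{B^r_{p,\theta}}=1$ and $\|f\|_1\gtrsim2^{-rn}n^\gamma$. We conclude as before.
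\end{proof}

\begin{rem}
The nodes of $A_n$ can also be used with other recovery methods. Under the hypotheses of Theorem \ref{thm:main}, suppose that $g$ agrees with $f$ at these nodes and that $\|g\|_{W^r_p}\le\|f\|_{W^r_p}$. Then $A_n(f-g)=0$, and therefore
\[
\|f-g\|_p\lesssim2^{-rn}\|f\|_{W^r_p}.
\]
Thus interpolation of minimal norm at these nodes has the optimal order. For $p=2$ this is kernel interpolation in the Korobov space, for which we obtain explicit nodes of optimal order in every dimension and for every $r>1/2$.
\end{rem}

\begin{thebibliography}{KPUU}

\bibitem[BSU]{BSU} F. Bartel, M. Sch\"afer and T. Ullrich, Constructive subsampling of finite frames with applications in optimal function recovery, Appl. Comput. Harmon. Anal. 65 (2023).

\bibitem[BU]{BU} G. Byrenheid and T. Ullrich, Optimal sampling recovery of mixed order Sobolev embeddings via discrete Littlewood--Paley type characterizations, Anal. Math. 43 (2017).

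\bibitem[Da]{Da} I. Daubechies, Ten Lectures on Wavelets, SIAM, Philadelphia, 1992.

\bibitem[DKU]{DKU} M. Dolbeault, D. Krieg and M. Ullrich, A sharp upper bound for sampling numbers in $L_2$, Appl. Comput. Harmon. Anal. 63 (2023).

\bibitem[Du]{Du} Dinh D\~ung, B-spline quasi-interpolation sampling representation and sampling recovery in Sobolev spaces of mixed smoothness, Acta Math. Vietnam. 43 (2018).

\bibitem[DTU]{DTU} Dinh D\~ung, V. Temlyakov and T. Ullrich, Hyperbolic Cross Approximation, Birkh\"auser, Cham, 2018.

\bibitem[FS]{FS} C. Fefferman and E. M. Stein, Some maximal inequalities, Amer. J. Math. 93 (1971).

\bibitem[Fr]{Fr} K. K. Frolov, Upper error bounds for quadrature formulas on function classes, Dokl. Akad. Nauk SSSR 231 (1976).

\bibitem[HLLT]{HLLT} Y. Han, J. Li, C.-C. Lin and C. Tan, A class of singular integrals associated with Zygmund dilations, arXiv preprint, 2017.

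\bibitem[JUV]{JUV} T. Jahn, T. Ullrich and F. Voigtlaender, Sampling numbers of smoothness classes via $\ell^1$-minimization, J. Complexity 79 (2023).

\bibitem[KPUU]{KPUU} D. Krieg, K. Pozharska, M. Ullrich and T. Ullrich, Sampling recovery in $L_2$ and other norms, arXiv:2305.07539.

\bibitem[KU]{KU} D. Krieg and M. Ullrich, Function values are enough for $L_2$-approximation, Found. Comput. Math. 21 (2021).

\bibitem[MSS]{MSS} A. W. Marcus, D. A. Spielman and N. Srivastava, Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem, Ann. of Math. 182 (2015).

\bibitem[Me]{Me} Y. Meyer, Wavelets and Operators, Cambridge University Press, 1992.

\bibitem[NSU]{NSU} N. Nagel, M. Sch\"afer and T. Ullrich, A new upper bound for sampling numbers, Found. Comput. Math. 22 (2022).

\bibitem[SU]{SU} W. Sickel and T. Ullrich, The Smolyak algorithm, sampling on sparse grids and function spaces of dominating mixed smoothness, East J. Approx. 13 (2007).

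\bibitem[Sm]{Sm} S. A. Smolyak, Quadrature and interpolation formulas for tensor products of certain classes of functions, Dokl. Akad. Nauk SSSR 148 (1963).

\bibitem[Te]{Te} V. N. Temlyakov, Approximate recovery of periodic functions of several variables, Mat. Sb. 128 (1985).

\bibitem[UU]{UU} M. Ullrich and T. Ullrich, The role of Frolov's cubature formula for functions with bounded mixed derivative, SIAM J. Numer. Anal. 54 (2016).

\end{thebibliography}

\end{document}
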